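\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\MM}{\mathbb M}
\newcommand{\nb}{\mathbf n}
\newcommand{\mb}{\mathbf m}
\newcommand{\bb}{\mathbf b}
\newcommand{\Jb}{\mathbf J}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\title[The twist grain boundary phase]{Nucleation of the twist grain boundary phase in chiral smectics}
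\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study de Gennes' functional for a chiral smectic A liquid crystal in a large three-dimensional sample. The director is free, the Frank constants are large, and the pitch is long compared with the layer spacing. We find the exact threshold at which smectic order appears in the bulk. Just beyond it, we prove that global minimizers form, to leading order, the twist grain boundary phase predicted by Renn and Lubensky in 1988: equal smectic blocks, rotated by equal angles and separated by walls of parallel screw dislocations. No symmetry is imposed on the competitors. The proof reduces the energy to an Abrikosov problem on a circle of wave vectors, whose minimizers we show to be regular polygons.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^3$ be a smooth bounded domain and $\Omega_L=L\Omega$, $L\geq1$. In de Gennes' theory \cite{dG,RL}, a chiral liquid crystal filling $\Omega_L$ has the free energy
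\begin{multline}\label{eq-E}
\mathcal E(\psi,\nb)=\int_{\Omega_L}\Big(|(\nabla-iq\nb)\psi|^2-r|\psi|^2+\tfrac12|\psi|^4\\
+K_1(\Div\nb)^2+K_2(\nb\cdot\curl\nb+1)^2+K_3|\nb\times\curl\nb|^2\Big)\,dx\,.
\end{multline}
The complex order parameter $\psi$ describes the smectic layers, and the unit vector field $\nb$ is the director. Lengths are scaled so that the preferred pitch is $2\pi$. Then $q$ is the ratio of the pitch to the layer spacing, and $r$ grows as the temperature falls. We put $K=\min(K_1,K_2,K_3)>0$ and omit the saddle-splay null Lagrangian. We minimize over $\psi\in H^1(\Omega_L;\C)$ and over unit fields whose divergence and curl lie in $L^2$. Minimizers exist by the direct method.

Write $x=(x',x_3)$ and $e(\theta)=(\cos\theta,\sin\theta)$. The second line of \eqref{eq-E} vanishes for $\nb_0(x)=(e(x_3),0)$. For a rigid motion $g(y)=x+Qy$ with $Q\in SO(3)$, define $\nb_g$ by $\nb_g(g(y))=Q\nb_0(y)$. We call these fields \emph{helices}. A helix is not normal to any family of layers, so the two lines of \eqref{eq-E} compete. For large $K$, three phases are expected as $r$ increases.
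\begin{enumerate}
\item In the cholesteric phase, $\nb$ is a helix and $\psi$ vanishes in the bulk.
\item In the \emph{twist grain boundary} (TGB) phase, blocks of flat layers are stacked along the axis of the helix. Consecutive blocks differ by a fixed rotation and meet along a wall of screw dislocations.
\item In the smectic phase, the twist is expelled.
\end{enumerate}
The second phase is the counterpart of the vortex lattice of a type II superconductor. Our purpose is to derive it from the minimization of \eqref{eq-E}.

\subsection{Earlier results}
Renn and Lubensky \cite{RL} predicted the TGB phase, and it was observed soon afterwards \cite{Go}. Near the cholesteric transition, they superposed equally spaced solutions of the linearized equation with equal amplitudes, and optimized within this family. This gives an upper bound on the energy. It leaves open whether minimizers have this structure.

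Bauman, Calderer, Liu and Phillips \cite{BCLP} proved that for large Frank constants the director is close to a helix, and estimated the order of magnitude of the transition temperature. We shall use the following result from their paper.

\begin{thm}[\cite{BCLP}]\label{thm-BCLP}
A unit vector field of class $H^1_{\rm loc}$ on a ball which satisfies $\curl\nb+\nb=0$ is a helix.
\end{thm}

Later work \cite{Pa,HP,Al,Ra,FKP} analyzes the first appearance of smectic order and the states concentrated near the boundary. We know of no earlier proof that global minimizers have the TGB structure, in any regime.

Our approach comes from the paper of Fournais and Kachmar \cite{FK} on planar superconductors near the second critical field. Their idea is that, at a small distance $\eps$ from the bulk threshold, $\eps^{-1/2}\psi$ is forced into the infinitely degenerate ground space of the linear operator. Blow-up limits are entire solutions of the linear equation, and a quartic (Abrikosov) problem on the ground space gives the energy. In a sample of size $L$, this energy dominates that of the boundary once $\eps^2L\gg1$.

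For superconductors the ground space is the lowest Landau level, where the triangular value of the Abrikosov constant was recently established; see \cite{DS}. For \eqref{eq-E} the Abrikosov problem is different, and so is its value. There is also no spectral gap above the ground space, and no gauge invariance with which to control $\nb$.

\subsection{Main results}
Let $\T=\R/2\pi\Z$, and let $\langle\cdot\rangle$ denote the mean over $\T$. For $k\geq0$, let $\lambda(k)$ be the lowest eigenvalue of the Mathieu operator
\begin{equation}\label{eq-Mathieu}
-\partial_t^2+k^2+q^2-2qk\cos t\quad\text{on }L^2(\T)\,,
\end{equation}
and let $f_k>0$ be its eigenfunction, with $\langle f_k^2\rangle=1$. For large $q$, the function $\lambda$ attains its minimum $\lambda_*$ at a single point $k_*>0$ (Lemma~\ref{lem-k}). Put $f=f_{k_*}$. For a finitely supported $a:\T\to\C$, the function
\[
\Psi_a(x)=\sum_\theta a_\theta\,e^{ik_*e(\theta)\cdot x'}f(x_3-\theta)
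\]
solves
\begin{equation}\label{eq-lin}
-(\nabla-iq\nb_0)^2\Psi=\lambda_*\Psi\quad\text{in }\R^3\,.
\end{equation}
Each term is a block of layers with normal $e(\theta)$, located near $x_3=\theta$ modulo $2\pi$. The mean of $|\Psi_a|^2$ over $\R^3$ is $\|a\|^2=\sum|a_\theta|^2$. Let $\mathcal Q(a)$ be the mean of $|\Psi_a|^4$, and set
\[
\beta=\inf_{a\neq0}\mathcal Q(a)/\|a\|^4\,.
\]
We say that $a$ is \emph{regular of order $N$} if its support is a coset $\theta_0+\frac{2\pi}N\Z$ and $|a|$ is constant there. Let $\beta_N$ be the minimum of the same ratio over such $a$, and let $\mathcal N=\{N:\beta_N=\beta\}$. By Theorem~\ref{thm-poly} below, $\mathcal N$ has one or two elements when $q$ is large. The \emph{TGB states} are the elements of
\[
\mathcal T=\{\Psi_a:\ a\text{ is regular of some order }N\in\mathcal N,\ \|a\|^2=1/\beta\}\,.
\]

\begin{thm}\label{thm-main}
There is a universal constant $q_0$ with the following property. Fix $q\geq q_0$, put $\eps=r-\lambda_*$, and let $(\psi,\nb)$ be any minimizer of \eqref{eq-E}.
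\begin{enumerate}
\item There are $K_0$ and $C$, depending only on $q$ and $\Omega$, such that for $K\geq K_0$, $0\leq r\leq\lambda_*+1$ and $L\geq1$,
\[
-[\eps]_+^2|\Omega_L|-CL^2\leq\mathcal E(\psi,\nb)\leq-\frac{[\eps]_+^2}{2\beta}|\Omega_L|+CL^2,\qquad
\int_{\Omega_L}|\psi|^4\leq C([\eps]_+^2L^3+L^2)\,.
\]
\item Let $\eps\to0_+$, $K\to\infty$ and $\eps^2L\to\infty$, at arbitrary rates. Then
\[
\mathcal E(\psi,\nb)=-\frac{\eps^2}{2\beta}|\Omega_L|\,(1+o(1))\,.
\]
Moreover, fix $R,\eta>0$. For every $x\in\Omega_L$ outside a set of volume $o(L^3)$, there are a rigid motion $g$ with $g(0)=x$ and a state $\Psi\in\mathcal T$ such that
\begin{equation}\label{eq-local}
\|\nb-\nb_g\|_{L^2(B(x,R))}+\|\eps^{-1/2}\psi\circ g-\Psi\|_{L^\infty(B(0,R))}\leq\eta\,.
\end{equation}
\end{enumerate}
\end{thm}

By the first part, for all fixed $K\geq K_0$ the bulk transition is continuous and occurs exactly at $r=\lambda_*$. The second part is local and of leading order. It does not assert long range order at a fixed $\eps>0$. It does, however, locate the dislocations.

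\begin{corol}\label{cor}
Let $q\geq q_0$ and let $\Psi\in\mathcal T$ have the angles $\theta_j=\theta_0+2\pi j/N$, $j\in\Z$. Put
\[
l_b=\frac{2\pi}N\,,\qquad l_d=\frac{\pi}{k_*\sin(\pi/N)}\,.
\]
Each plane $x_3=\theta_j+l_b/2$ contains a family of lines, parallel to $\nb_0$ and spaced by $l_d$, with the following property. Surround each line by the rectangular tube of half-height $l_b/20$ and half-width $l_d/20$. If \eqref{eq-local} holds with $\eta\leq\eta_0(q)$, then within $B(0,R)$ the function $\psi\circ g$ has no zeros outside the tubes, and has degree $\pm1$ around each cross section of a tube.
\end{corol}

The main ingredient is the exact solution of the Abrikosov problem. Define
\begin{equation}\label{eq-Theta}
\Theta(t)=\sum_{n\in\Z}(1-2tn^2)e^{-tn^2}=4\pi^{5/2}t^{-3/2}\sum_{n\geq1}n^2e^{-\pi^2n^2/t}\,,
\end{equation}
where the second form follows from Poisson summation. Differentiating the first series for $t>3/2$ and the second for $t<2\pi^2/3$ shows that $\Theta'>0$. Let $\alpha$ be the solution of $\Theta(\alpha)=\frac12$. Evaluating the first series gives $\frac52<\alpha<3$; numerically $\alpha\approx2.994$. Put $\ell=\sqrt{2\alpha}$.

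\begin{thm}\label{thm-poly}
For $q\geq q_0$ the infimum $\beta$ is attained, and every minimizer is regular. If $\|a^j\|=1$ and $\mathcal Q(a^j)\to\beta$, then along a subsequence there are $N\in\mathcal N$, $\theta_0\in\T$ and points $\theta^j_l\to\theta_0+2\pi l/N$, $1\leq l\leq N$, with $|a^j(\theta_l^j)|^2\to1/N$. As $q\to\infty$,
\[
\max_{N\in\mathcal N}\Big|N-\frac{2\pi\sqrt q}{\ell}\Big|\leq\frac12+o(1)\,,\qquad
\beta=\frac{\ell}{\sqrt{2\pi}}\Big(1+4\sum_{n\geq1}e^{-\alpha n^2}\Big)+O(q^{-1})\,.
\]
\end{thm}

The limit of $\beta$ is about $1.172$, compared with $1.160$ for the triangular vortex lattice. The ratio $l_b/l_d$ tends to $\alpha/\pi\approx0.953$. The horizontal wave vectors of a TGB state form a regular $N$-gon with $N$ large, so these states are quasicrystalline, a possibility already noted in \cite{RL}.

Section~\ref{sec-prel} contains a priori estimates and a model problem on the line. Section~\ref{sec-Ab} proves Theorem~\ref{thm-poly} and extends it to stationary random solutions of \eqref{eq-lin}. Sections~\ref{sec-ub} and~\ref{sec-lb} bound the energy from above and below, and Section~\ref{sec-proof} completes the proofs.

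\section{Preliminaries}\label{sec-prel}

In Subsections~\ref{ss-Mathieu}, \ref{ss-line} and~\ref{ss-finite}, constants are universal and $o(1)$ refers to $q\to\infty$. Elsewhere constants may depend on $q$ and $\Omega$.

\subsection{A priori estimates}
Let $0\leq r\leq\lambda_*+1$ and let $(\psi,\nb)$ be a minimizer. Truncating $|\psi|$ shows that $|\psi|^2\leq r$. Also,
\begin{equation}\label{eq-EL}
-(\nabla-iq\nb)^2\psi=(r-|\psi|^2)\psi\,.
\end{equation}
In divergence form, this equation has principal part $-\Delta$ and bounded coefficients. For $B(z,2)\subset\Omega_L$, interior elliptic estimates therefore give
\begin{equation}\label{eq-ell}
\begin{aligned}
\|\psi\|_{W^{1,4}(B(z,1))}&\leq C\|\psi\|_{L^2(B(z,2))}\,,\\
\|\psi\|_{H^2(B(z,1))}&\leq C\|\psi\|_{L^2(B(z,2))}+C\|\Div\nb\|_{L^2(B(z,2))}\,.
\end{aligned}
\end{equation}

Let $R_t$ be the rotation of angle $t$ about the third axis. The screw motions $S_z(y)=z+R_{z_3}y$ form a transitive group which preserves $\nb_0$. Hence every helix can be written $\nb_g$ with $g(0)$ prescribed. The translations preserving $\nb_0$ form the group $\Lambda=\R^2\times2\pi\Z$.

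Put $\nb_1=\partial_3\nb_0$. An infinitesimal rotation $\omega$ changes $\nb_0$ by $\omega\times\nb_0-(\omega\times x)_3\,\nb_1$, which vanishes on a ball only if $\omega=0$. Two helices that agree on a ball agree everywhere. So the helices form a compact three-dimensional submanifold of $L^2(B)$ for each ball $B$. In particular, any two helices $\mb,\mb'$ are given by motions $z+Qy$ and $z+Q'y$ with
\begin{equation}\label{eq-QQ}
|Q-Q'|\leq C\|\mb-\mb'\|_{L^2(B(z,1))}\,.
\end{equation}

Extend $\nb$ by $\nb_0$ outside $\Omega_L$, and put
\[
\delta_\rho(z)=\min_{\mb\text{ helix}}\|\nb-\mb\|_{L^2(B(z,\rho))}\,,\qquad
\mathcal D(U)=\int_U|\curl\nb+\nb|^2+(\Div\nb)^2\,,\qquad\mathcal D=\mathcal D(\Omega_L)\,.
\]
The second line of \eqref{eq-E} contributes at least $K\mathcal D$.

\begin{lem}\label{lem-Korn}
For every $\rho\geq1$ we have $\sum_{z\in\Z^3}\delta_\rho(z)^2\leq C_\rho(\mathcal D+L^2)$.
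\end{lem}

\begin{proof}
We first solve the linearized problem $\curl v+v=0$, $v\cdot\nb_0=0$ on a ball. Write $v=\varphi\nb_1+\zeta e_3$, $X=\nb_0\cdot\nabla$ and $Y=\nb_1\cdot\nabla$. The equation and its consequence $\Div v=0$ read
\[
X\varphi=-\zeta\,,\qquad X\zeta=0\,,\qquad Y\zeta=\partial_3\varphi\,,\qquad Y\varphi=-\partial_3\zeta\,.
\]
Since $[\partial_3,X]=Y$ and $[X,Y]=0$, we get $0=\partial_3X\zeta=Y\zeta-XY\varphi=2Y\zeta$. Thus $\zeta=\zeta(x_3)$ and $\varphi=\varphi(x')$. The first and last equations now show that $\varphi$ is affine and determines $\zeta$. The solution space has dimension at most three, so it is the tangent space to the helices at $\nb_0$.

We claim that for every $\eta>0$ and every ball $B(z,3)\subset\Omega_L$,
\begin{equation}\label{eq-absorb}
\delta_2(z)\leq\eta\,\delta_3(z)+C_\eta\mathcal D(B(z,3))^{1/2}\,.
\end{equation}
Otherwise there are unit fields $\nb^j$ violating this with $C_\eta=j$. We may take $z=0$ and assume that $\nb_0$ realizes $t_j=\delta_3(0)$. The fields are bounded in $H^1_{\rm loc}$, so $t_j\to0$ by Theorem~\ref{thm-BCLP}. The fields $v_j=(\nb^j-\nb_0)/t_j$ have norm one in $L^2(B(0,3))$, while $\curl v_j+v_j$ and $\Div v_j$ tend to zero. A subsequence therefore converges in $L^2(B(0,2))$ to some $v$. Since $2v_j\cdot\nb_0=-t_j|v_j|^2$, the limit solves the linearized problem. It is thus tangent to the helices, which gives $\delta_2(0)=o(t_j)$, a contradiction.

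Comparing helices on overlapping balls by \eqref{eq-QQ} gives $\sum\delta_\rho(z)^2\leq C_\rho\sum\delta_2(z)^2$. Now square \eqref{eq-absorb} and sum, using $\delta_2\leq C$ for the $O(L^2)$ balls that meet $\partial\Omega_L$. For small $\eta$ the terms $\delta_3^2$ are absorbed.
\end{proof}

\subsection{The Mathieu operator}\label{ss-Mathieu}
With $h=(qk)^{-1/4}$, the operator \eqref{eq-Mathieu} equals $(k-q)^2+h^{-4}P_h$, where $P_h=-h^4\partial_t^2+2(1-\cos t)$. We use the standard results for a single nondegenerate well \cite{HS}, \cite[Chapters 2--4]{He}. The two lowest eigenvalues of $P_h$ are $h^2+O(h^4)$ and $3h^2+O(h^4)$. The Agmon distance is $\Phi(t)=4(1-\cos\frac t2)$ for $|t|\leq\pi$, and the even function $F=f_k/f_k(0)$ satisfies
\begin{equation}\label{eq-WKB}
e^{\Phi/h^2}F=A+O(h^2)\ \text{ in }C^\infty((-\pi,\pi))\,,\qquad
|F^{(j)}|\leq C_{j,\eta}\,e^{(\eta-\Phi)/h^2}\ \text{ on }[-\pi,\pi]
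\end{equation}
for every $\eta>0$. Here $A$ is smooth, even and positive.

\begin{lem}\label{lem-k}
For large $q$, the function $\lambda$ has a unique minimum point $k_*$. Moreover $\lambda''(k_*)>0$, $k_*=q+O(1)$ and $\lambda_*=q+O(1)$.
\end{lem}

\begin{proof}
Since $\lambda(q)\leq2q$ and $\lambda(k)\geq(k-q)^2$, we need only consider $|k-q|\leq2\sqrt q$. There the spectral gap of \eqref{eq-Mathieu} is at least $q$, and $\langle(1-\cos t)^jf_k^2\rangle=O(q^{-j})$ by \eqref{eq-WKB}. Perturbation theory gives
\[
\lambda'(k)=2(k-q)+2q\langle(1-\cos t)f_k^2\rangle\,,\qquad
\lambda''(k)\geq2-8q\langle(1-\cos t)^2f_k^2\rangle\geq1\,,
\]
and the assertions follow.
\end{proof}

From now on $k=k_*$, and
\[
T=\frac{2\pi}{h\ell}=\frac{2\pi\sqrt q}\ell+o(1)\,,\qquad G(s)=e^{-\alpha s^2}\,.
\]
Put $\tilde f=f\,f(\cdot-\pi)$, which has period $\pi$, and
\[
\Gamma_1(\theta)=\langle f^2f^2(\cdot-\theta)\rangle\,,\qquad\Gamma_2(\theta)=\langle\tilde f\,\tilde f(\cdot-\theta)\rangle\,.
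\]
Fix an even $\zeta\in C_0^\infty((-4,4))$, $\zeta\geq0$, whose translates by $2\pi\Z$ sum to one. With $\theta=h\ell s$, define
\[
G_h(s)=\zeta(\theta)\frac{\Gamma_1(\theta)}{\Gamma_1(0)}\,,\qquad
\gamma_h(s)=\frac{\Gamma_2(\theta)}{\Gamma_2(0)}\,,\qquad
\varkappa=\frac{\Gamma_2(0)}{\Gamma_1(0)}\,.
\]

\begin{lem}\label{lem-ker}
We have $\Gamma_1(0)=\sqrt{2\pi}\,h^{-1}(1+O(h^2))$ and $\varkappa\leq e^{-c/h^2}$. Together with their first three derivatives, $G_h-G$ on $\R$ and $\gamma_h-G^{1/\sqrt2}$ on $[-T/4,T/4]$ are $O(h^2e^{-|s|})$.
\end{lem}

\begin{proof}
Note that $\Phi(t)=t^2/2+O(t^4)$ and $\Phi(\frac\pi2+t)+\Phi(\frac\pi2-t)=2\Phi(\frac\pi2)+\sqrt2\,\Phi(t)$. For $|hy|\leq1$, \eqref{eq-WKB} therefore gives
\[
\frac{f^2(hy)}{f^2(0)}=e^{-y^2}+O(h^2e^{-y^2/2})\,,\qquad
\frac{\tilde f(\frac\pi2+hy)}{\tilde f(\frac\pi2)}=e^{-y^2/\sqrt2}+O(h^2e^{-y^2/2})\,,
\]
and these expansions may be differentiated in $y$. On the rest of a period, both quotients and their derivatives are $O(e^{-c/h^2})$. So is $\tilde f(\frac\pi2)/f^2(0)$. Take autocorrelations and put $y=\ell s$.
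\end{proof}

\subsection{The limiting problem on the line}\label{ss-line}
Let $\mu=\sum p_s\delta_s$ be a positive $T$-periodic measure on $\R$, with finitely many atoms and mass $T$ in each period. Define
\[
I(\mu)=\sum_{s\in[0,T)}p_s\Big(p_s+2\sum_{s'\in\R,\ s'\neq s}p_{s'}G(s-s')\Big)\,,\qquad
E(d)=d\Big(1+4\sum_{n\geq1}G(nd)\Big)\,.
\]
We write $I_h$ and $E_h$ when $G$ is replaced by $G_h$. Equal atoms with spacing $d$ have $I=TE(d)$. Since $E'(d)=2\Theta(\alpha d^2)-1$, we have $E'(1)=0<E''(1)$. From this and $\alpha>\frac52$,
\begin{equation}\label{eq-num}
4\sum_{n\geq1}(2\alpha n^2-1)G(n)=1\,,\qquad\sum_{n\geq1}G(n)<\frac1{12}\,.
\end{equation}

We bound $I$ by the linear programming method of Cohn and Kumar \cite{CK}. The auxiliary function below is of the type constructed in \cite{CK,CLV}. The role of $\alpha$ is to make $w(0)=1$, which allows arbitrary weights and any number of atoms.

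\begin{lem}\label{lem-w}
There is a continuous even function $w=O(s^{-2})$ with $w(0)=1$ and $w\leq2G$, where equality holds only on $\Z\setminus\{0\}$. Its transform $\widehat w(\xi)=\int w(s)e^{-2\pi is\xi}ds$ is positive on $(-1,1)$ and zero elsewhere, and $\widehat w(0)=E(1)$.
\end{lem}

\begin{proof}
Let $\mathsf S(s)=(\sin\pi s/\pi s)^2$ and
\[
w(s)=\mathsf S(s)+2\sum_{n\neq0}\big(G(n)+G'(n)(s-n)\big)\mathsf S(s-n)\,.
\]
Then $w(0)=1$. The transforms of $\mathsf S$ and $s\mathsf S$ are supported in $[-1,1]$, where they equal $1-|\xi|$ and $(2\pi i)^{-1}\operatorname{sgn}\xi$. For $0<\eta\leq1$ and $y_n=2\pi n\eta$, we obtain with \eqref{eq-num}
\[
\widehat w(1-\eta)=4\eta\sum_{n\geq1}G(n)\Big[2\alpha n^2\Big(1-\frac{\sin y_n}{y_n}\Big)-(1-\cos y_n)\Big]\,.
\]
At $\eta=1$ this is $E(1)$. Each bracket is positive, because $2\alpha>3$ and $3(1-\frac{\sin y}y)\geq1-\cos y$ for $y>0$. The last inequality holds since $y-\frac{3\sin y}{2+\cos y}$ has derivative $\big(\frac{1-\cos y}{2+\cos y}\big)^2$.

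Combining the terms $\pm n$ and using \eqref{eq-num}, we find for $u=s^2<0$
\[
\frac{w(s)}{2\mathsf S(s)}=2\sum_{n\geq1}n^2G(n)\Big[\frac{2\alpha n^2-3}{n^2-u}+\frac{2n^2}{(n^2-u)^2}\Big]=\int_\alpha^\infty e^{(t-\alpha)u}\,\Theta'(t)\,dt\,.
\]
The second series in \eqref{eq-Theta} gives the classical formula (see \cite{BPY})
\[
\int_0^\infty e^{-ty^2}\Theta'(t)\,dt=4\pi^2y^2\sum_{n\geq1}ne^{-2\pi ny}=\frac1{\mathsf S(iy)}\,,\qquad y>0\,.
\]
Subtracting and continuing analytically, we get for all real $s$
\[
2G(s)-w(s)=2\mathsf S(s)\int_0^\alpha e^{(t-\alpha)s^2}\Theta'(t)\,dt\,.
\]
The integral lies in $(0,\frac12]$, which proves the remaining assertions.
\end{proof}

Call an atom \emph{heavy} if $p_s\geq\frac12$, and \emph{light} otherwise.

\begin{prop}\label{prop-line}
For any period $T\geq1$ we have $I(\mu)\geq TE(1)$. For every $\eta>0$ there is $\delta>0$, independent of $T$, such that $I(\mu)\leq TE(1)+\delta$ implies the following. Heavy atoms exist. Their weights and consecutive distances lie in $[1-\eta,1+\eta]$. The light atoms between two consecutive heavy ones have total weight at most $\eta$.
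\end{prop}

\begin{proof}
Let $c_m$ be the Fourier coefficients of $\mu$, so that $c_0=1$. By Poisson summation,
\begin{equation}\label{eq-LP}
I(\mu)-TE(1)=T\sum_{m\neq0}\widehat w(m/T)|c_m|^2+\sum_{s\in[0,T)}\sum_{s'\neq s}p_sp_{s'}(2G-w)(s-s')\,.
\end{equation}
Both terms are nonnegative.

Take any sequence of measures along which \eqref{eq-LP} tends to zero. If $\widehat\varphi\in C_0^\infty((-1,1))$, the first term and the Cauchy--Schwarz inequality give $\mu*\varphi\to\widehat\varphi(0)$ uniformly. Choosing $\varphi\geq0$ bounds the mass of all unit intervals. A subsequence then converges vaguely to a measure $\mu_\infty$ with $\widehat\mu_\infty=\delta_0$ on $(-1,1)$. By the second term, $\mu_\infty$ is carried by a translate of $\Z$, say by $\Z$. Then $\widehat\mu_\infty$ has period one, so $\mu_\infty=\sum_n\delta_n$.

Since $2G-w\geq c$ on $[-\frac12,\frac12]$, we also have $(\sum p_s)^2-\sum p_s^2\to0$ on each interval $|s-n|<\frac14$. So one atom in that interval has weight tending to one. If the proposition failed, translating a point of failure to the origin would contradict this description.
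\end{proof}

\section{The Abrikosov problem}\label{sec-Ab}

\subsection{Finite sums of blocks}\label{ss-finite}
We use the elementary fact that
\begin{equation}\label{eq-res}
e(\theta_1)+e(\theta_2)=e(\theta_3)+e(\theta_4)\iff\{\theta_1,\theta_2\}=\{\theta_3,\theta_4\}\ \text{ or both sums vanish.}
\end{equation}
Normalize $\|a\|^2=T$. Let $\mu$ be the $T$-periodic measure with weight $|a_\theta|^2$ at $s=\theta/(h\ell)$, and put $b_\theta=a_\theta a_{\theta+\pi}$. Expanding $|\Psi_a|^4$ and using \eqref{eq-res} gives
\begin{equation}\label{eq-Q}
\frac{\mathcal Q(a)}{\Gamma_1(0)}=I_h(\mu)+\varkappa P(a)\,,\qquad
P(a)=\sum_{\theta-\theta'\notin\pi\Z}\gamma_h(s-s')\,b_\theta\overline{b_{\theta'}}\,.
\end{equation}
Since $|\gamma_h|\leq1$, we have $|P(a)|\leq(\sum|b_\theta|)^2\leq T^2$.

\begin{proof}[Proof of Theorem~\ref{thm-poly}]
\emph{Step 1: approximate structure.}
Cut a period into intervals of lengths between $\frac12$ and $1$, with masses $m_j$. Then $\sum m_j^2\leq CI(\mu)$, while Lemma~\ref{lem-ker} gives $|I_h(\mu)-I(\mu)|\leq Ch^2\sum m_j^2$. Hence $I_h=(1+O(h^2))I$.

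A regular $a$ whose order is the integer nearest to $T$ has $I=TE(1)+O(h)$. By Proposition~\ref{prop-line}, the infimum of \eqref{eq-Q} is therefore $TE(1)+O(h)$. This gives the expansion of $\beta$.

From now on, let \eqref{eq-Q} be within $h$ of its infimum. Then $I(\mu)\leq TE(1)+Ch$, so Proposition~\ref{prop-line} applies with $\eta=o(1)$. Let $N$ be the number of heavy atoms in a period, $s_j$ their positions, $p_j$ their weights and $d_j=s_{j+1}-s_j$. Let $m$ be the light mass in a period. Put
\[
d=T/N=1+o(1)\,,\qquad\mathcal R^2=m+\sum_{j=1}^N\big((p_j-d)^2+(d_j-d)^2\big)\,.
\]

\emph{Step 2: light atoms.}
Let $\mu_0$ be the heavy part of $\mu$. Let $\mu'$ be obtained by adding each light weight to the preceding heavy atom. By Poisson summation and $\alpha<3$,
\[
\sum_{n\in\Z}G(s-n)\geq1-2\sum_{n\geq1}e^{-3n^2}>0.9\,.
\]
Since $G_h\geq0$, it follows that $I_h(\mu)\geq I_h(\mu_0)+(3.6-o(1))m$. Between $\mu_0$ and $\mu'$, the derivative of $I_h$ with respect to each weight is $2E(1)+o(1)$, and $2E(1)<\frac83$ by \eqref{eq-num}. Thus
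\begin{equation}\label{eq-light}
I_h(\mu)\geq I_h(\mu')+\tfrac12m\,.
\end{equation}

\emph{Step 3: convexity.}
As a function of the weights $p_j'$ of $\mu'$ and of the gaps, indexed by $\Z/N\Z$,
\[
I_h(\mu')=\sum_j(p_j')^2+4\sum_j\sum_{n\geq1}p_j'p_{j+n}'\,G_h(d_j+\dots+d_{j+n-1})\,.
\]
First replace $G_h$ by $G$ and set all variables equal to one. Half the Hessian in a direction $(u_j,v_j)$ is then
\[
\sum_ju_j^2+4\sum_{j,n}\Big[G(n)u_ju_{j+n}+G'(n)(u_j+u_{j+n})v_{j,n}+\tfrac12G''(n)v_{j,n}^2\Big]\,,
\]
where $v_{j,n}=v_j+\dots+v_{j+n-1}$. Since $2\alpha>5$, we have $G''(n)>0$ and $G'(n)^2\leq\frac54G(n)G''(n)$. Completing the square, each bracket is at least
\[
\tfrac18G''(n)v_{j,n}^2+G(n)\big(u_ju_{j+n}-\tfrac56(u_j+u_{j+n})^2\big)\geq\tfrac18G''(n)v_{j,n}^2-\tfrac76G(n)(u_j^2+u_{j+n}^2)\,.
\]
By \eqref{eq-num}, the total is at least $\frac29\sum u_j^2+\frac12G''(1)\sum v_j^2$.

By Lemma~\ref{lem-ker} and $\sum_jv_{j,n}^2\leq n^2\sum_jv_j^2$, the true Hessian differs from this one by $o(1)$ in operator norm whenever all variables are $1+o(1)$. So $I_h$ is uniformly convex there. At the point where all variables equal $d$, cyclic symmetry shows that the gradient is normal to the constraints $\sum p_j'=\sum d_j=T$. With \eqref{eq-light} and $\sum(p_j'-p_j)^2\leq\eta m$, we conclude that
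\begin{equation}\label{eq-conv}
I_h(\mu)\geq TE_h(d)+c\,\mathcal R^2\,.
\end{equation}

\emph{Step 4: antipodal pairs.}
Let $P_N$ be the minimum of $P$ over regular $a$ of order $N$ with $\|a\|^2=T$. We claim that
\begin{equation}\label{eq-pair}
P(a)\geq P_N-T^C\mathcal R^2\,.
\end{equation}
Since $|P|\leq T^2$, we may assume $\mathcal R\leq T^{-10}$. The displacements $\tau_j=s_j-s_0-jd$ satisfy $|\tau_j|\leq\sqrt N\mathcal R$. So two heavy atoms can be antipodal only if their indices differ by $N/2$. The sum of those $|b_\theta|$ which involve a light atom is at most $2\sqrt{Tm}$. For odd $N$ this gives $|P(a)|\leq4Tm$, while $P_N=0$, and the claim follows.

Let $N=2M$. Let $\mathsf C$ be the $M\times M$ circulant matrix with zero diagonal and off-diagonal entries $\gamma_h((i-j)d)$. For regular $a$ we have $P=4d^2(\mathsf Cz,z)$, where $z\in\C^M$ lists the phases of the $b_\theta$. The eigenvalues of $\mathsf C$ are the values on $\frac{2\pi}M\Z$ of
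\[
\sigma(\xi)=2\sum_{1\leq n\leq M/2}\gamma_h(nd)\cos n\xi\,,
\]
where a term with $n=M/2$ is halved. Lemma~\ref{lem-ker} gives $\gamma_h(d)-\sum_{2\leq n\leq M/2}n^2\gamma_h(nd)\geq c$. Hence $-\sigma'(\xi)\geq c\sin\xi$ on $[0,\pi]$.

The lowest eigenvalue $\sigma_*$ thus belongs to the one or two Fourier modes with $\xi$ nearest to $\pi$, and the gap above it is at least $cM^{-2}$. Testing with $(1,-1,0,\dots)$ gives $\sigma_*\leq-c$. Fourier modes have entries of modulus one, so $P_N=4d^2M\sigma_*$.

Suppose some heavy atom has no heavy antipode. Then $P(a)=4d^2(\mathsf Cz,z)+O(T^3\mathcal R)$ for a vector with $|z|^2\leq M-1$. Hence $P(a)\geq P_N$.

Otherwise light atoms pair only with light atoms, and contribute $O(Tm)$. Put $\rho_j=\sqrt{p_jp_{j+M}}-d$. Both $\rho$ and $\tau$ are $M$-periodic, and Taylor's formula gives
\[
P(a)=4d^2(\mathsf Cz,z)+\mathcal L_z(\rho,\tau)+O(T^3\mathcal R^2)\,,\qquad|z_j|=1\,,
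\]
where $\mathcal L_z$ is linear in $(\rho,\tau)$ and sesquilinear in $z$. Let $z^0$ be a multiple of a single Fourier mode, with entries of modulus at most one. Then $\mathcal L_{z^0}$ is unchanged by cyclic shifts and by adding a constant to $\tau$. It is therefore a multiple of $\sum_{j=1}^M\rho_j=-m/2+O(\mathcal R^2)$. Consequently
\[
|\mathcal L_z(\rho,\tau)|\leq CT^3\big(|z-z^0|\,\mathcal R+\mathcal R^2\big)\,.
\]
Let $z^\perp$ be the part of $z$ orthogonal to the lowest eigenspace, so that $(\mathsf Cz,z)\geq M\sigma_*+cM^{-2}|z^\perp|^2$. By Young's inequality, \eqref{eq-pair} follows if we can choose $z^0$ with $|z-z^0|\leq C|z^\perp|$.

This is clear if $M$ is even or if $|z^\perp|^2\geq M/2$. In the remaining case, write $z_j=c_+e^{ij\xi}+c_-e^{-ij\xi}+z_j^\perp$ with $\xi=\pi-\pi/M$. Then
\[
0=\sum_j|z_j|^2e^{-2ij\xi}=Mc_+\overline{c_-}+O(\sqrt M\,|z^\perp|)\,.
\]
One of $|c_\pm|$ is at least $\frac12$, so the other is $O(|z^\perp|/\sqrt M)$. Taking the larger mode as $z^0$ proves \eqref{eq-pair}.

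\emph{Step 5: conclusion.}
Since $\varkappa T^C\to0$, \eqref{eq-Q}, \eqref{eq-conv} and \eqref{eq-pair} give
\[
\mathcal Q(a)\geq T^2\beta_N+c\,\Gamma_1(0)\mathcal R^2\,.
\]
For fixed $q$, only finitely many $N$ occur. So $\beta$ is attained by a regular $a$. Along any minimizing sequence, $\mathcal R\to0$ and eventually $N\in\mathcal N$. For a minimizer, $\mathcal R=0$.

Finally, every $N\in\mathcal N$ has $T/N=1+o(1)$. For such $N$, Lemma~\ref{lem-ker} and $E'(1)=0$ give
\[
T^2\big(E_h(T/N)-E_h(1)\big)=\big(\tfrac12E''(1)+o(1)\big)(N-T)^2+O(h)|N-T|\,.
\]
The term $\varkappa P_N$ is exponentially small. Comparison with the integer nearest to $T$ yields $|N-T|\leq\frac12+o(1)$.
\end{proof}

\subsection{Stationary solutions}
Fix $q\geq q_0$. Blow-up limits need not be finite sums of blocks, so we extend Theorem~\ref{thm-poly}. The tool is the $L^4$ orthogonality of arcs of a circle, which goes back to Fefferman \cite{Fe} and Zygmund \cite{Zy}. For a random field $U$ on $\R^3$, write $\MM[U]=\frac1{2\pi}\int_0^{2\pi}\EE\,U(0,t)\,dt$.

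\begin{prop}\label{prop-stat}
Let $\PP$ be a $\Lambda$-invariant probability measure on $C(\R^3;\C)$, carried by solutions $V$ of \eqref{eq-lin}, with $\MM[|V|^4]<\infty$. Then
\[
\MM\big[\tfrac12|V|^4-|V|^2\big]\geq-\frac1{2\beta}\,.
\]
If equality holds, then $V\in\mathcal T$ almost surely.
\end{prop}

\begin{proof}
We write $\|\cdot\|_p$ for the norm of $L^p(\PP)$.

\emph{Step 1: spectral representation.}
The group $\Lambda$ acts unitarily and continuously on the separable space $L^2(\PP)$. By the spectral theorem, we may represent the horizontal translations as multiplication by $e^{ik\cdot x'}$, and the vertical one as multiplication by a function of modulus one. If a function of $k$ is the Fourier transform of a finite measure, it acts on every $L^p(\PP)$ with norm at most the total variation of that measure.

By elliptic regularity, $v(t)=V(0,t)$ is a smooth function with values in $L^4(\PP)$. At almost every point of the spectral representation, $|v|$ is periodic and
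\[
-v''+|k-qe(t)|^2v=\lambda_*v\,.
\]
By Floquet theory, a nonzero bounded solution requires $\lambda(|k|)\leq\lambda_*$, that is, $k=k_*e(\vartheta)$ for some $\vartheta$. It is then a multiple of $f(t-\vartheta)$, because the second solution $f\int f^{-2}$ is unbounded. Regarding $\vartheta$ as an operator, we obtain
\begin{equation}\label{eq-rep}
V(x)=e^{ik_*e(\vartheta)\cdot x'}f(x_3-\vartheta)\,Z\,,
\end{equation}
where $Z$ has spectrum in the circle $|k|=k_*$. As $Z$ is a multiple of $\int_0^{2\pi}v\,dt$, it belongs to $L^4(\PP)$.

\emph{Step 2: cutting into arcs.}
For large even $n$, cut the circle into $n$ equal arcs with midpoints $\theta_j$. Let $j^*$ be the index opposite to $j$. Only countably many lines through the origin have a nonzero spectral projection away from the origin, and we choose the endpoints off these lines.

Let $\{k\cdot\omega=0\}$ be a line through two endpoints. Take $\chi\in C_0^\infty(\R)$ equal to one near $0$, and $\chi_1\in C_0^\infty(\R^2\setminus\{0\})$ equal to one on the circle. The operators $\chi(k\cdot\omega/\eta)\chi_1(k)$ are uniformly bounded on all $L^p(\PP)$. As $\eta\to0$ they tend strongly to zero on $L^2$, and hence on $L^4$, by H\"older's inequality and the density of $L^\infty$. Removing these pieces from $Z$, one line at a time, we find $Z_1,\dots,Z_n\in L^4(\PP)$ such that
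\[
\Big\|Z-\sum_jZ_j\Big\|_4\leq1/n
\]
and $Z_j$ has spectrum in a compact part of the $j$-th open arc.

Let $Y_j\in L^4(\PP)$ be any variables with such spectra. The spectrum of a product lies in the sum of the spectra. By \eqref{eq-res}, $\EE\,Y_iY_j\overline{Y_l}\,\overline{Y_m}$ therefore vanishes unless $\{i,j\}=\{l,m\}$ or $(j,m)=(i^*,l^*)$. Hence
\[
\Big\|\sum_jY_j\Big\|_4^4=\EE\Big[\sum_j|Y_j|^4+2\sum_j\sum_{l\neq j,j^*}|Y_j|^2|Y_l|^2+\Big|\sum_jY_jY_{j^*}\Big|^2\Big]\,,
\]
and in particular
\begin{equation}\label{eq-orth}
\sum_j\|Y_j\|_4^4\leq\Big\|\sum_jY_j\Big\|_4^4\leq3n\sum_j\|Y_j\|_4^4\,.
\end{equation}

Take $Y_j=(f(t-\vartheta)-f(t-\theta_j))Z_j$. On the $j$-th arc, this multiplier agrees with a function of the single variable $k\cdot e(\theta_j+\frac\pi2)$, supported in an interval of length $C/n$, whose $l$-th derivative is $O(n^{l-1})$. Its kernel has mass $O(1/n)$, so $\|Y_j\|_4\leq Cn^{-1}\|Z_j\|_4$. Applying \eqref{eq-orth} to the $Y_j$ and to the $Z_j$ gives $\|\sum Y_j\|_4^4\leq Cn^{-3}$.

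Define random amplitudes by $a_{\theta_j}=Z_j$. The last estimate and \eqref{eq-rep} show that
\begin{equation}\label{eq-approx}
\sup_t\|V(0,t)-\Psi_a(0,t)\|_4\to0\,,\qquad\|V(x)-\Psi_a(x)\|_2\leq C\,\frac{1+|x'|}n\,.
\end{equation}
The quadruples of indices that survive the expectation are those that appear in $\mathcal Q(a)$. So $\MM[|\Psi_a|^4]=\EE\,\mathcal Q(a)$, and likewise $\MM[|\Psi_a|^2]=\EE\|a\|^2$. Therefore
\begin{equation}\label{eq-sos}
\MM\big[\tfrac12|V|^4-|V|^2\big]+\frac1{2\beta}=\lim_{n\to\infty}\frac12\,\EE\Big[\big(\mathcal Q(a)-\beta\|a\|^4\big)+\beta\big(\|a\|^2-\beta^{-1}\big)^2\Big]\geq0\,.
\end{equation}

\emph{Step 3: the case of equality.}
Suppose \eqref{eq-sos} vanishes. Then $\|a\|^2\to1/\beta$ and $\mathcal Q(a)/\|a\|^4\to\beta$ in probability. Write $a=a'+a''$, where $a'$ keeps the entries with $|a_\theta|^2\geq(2\beta\max\mathcal N)^{-1}$. Fix $R>0$ and put
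\[
\mathsf d(U)=\min\big(1,\dist_{L^2(B(0,R))}(U,\mathcal T)\big)\,.
\]
A horizontal translation changes only the phases of the amplitudes. By Theorem~\ref{thm-poly}, both $\|a''\|$ and $\sup_{x'}\mathsf d(\Psi_{a'}(\cdot+x'))$ tend to zero in probability.

Fix $\delta>0$, and let $X$ be an independent centered Gaussian vector in $\R^2$ with covariance $(\delta n)^2\mathrm{Id}$. The vectors $k_j=k_*e(\theta_j)$ are $c/n$-separated. So the matrix with entries $\EE\,e^{i(k_j-k_l)\cdot X}=e^{-\delta^2n^2|k_j-k_l|^2/2}$ has row sums at most $C_\delta$. It follows that the average over $X$ of $|\Psi_{a''}(x+X)|^2$ is at most $C_\delta\|a''\|^2$. Hence $\EE\,\mathsf d(\Psi_a(\cdot+X))\to0$.

By stationarity and \eqref{eq-approx}, letting $n\to\infty$,
\[
\EE\,\mathsf d(V)=\EE\,\mathsf d(V(\cdot+X))\leq C_R\,\delta\,.
\]
Since $\delta$ and $R$ are arbitrary and $\mathcal T$ is compact, $V\in\mathcal T$ almost surely.
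\end{proof}

\section{Upper bound of the energy}\label{sec-ub}

\begin{prop}\label{prop-ub}
For $\eps\leq1$ we have $\displaystyle\min\mathcal E\leq-\frac{[\eps]_+^2}{2\beta}|\Omega_L|+CL^2$.
\end{prop}

\begin{proof}
For $\eps\leq0$, use $(0,\nb_0)$. For $\eps>0$, use $(\sqrt\eps\,\Psi_a,\nb_0)$, where $a$ attains $\beta$ and $\|a\|^2=1/\beta$. By \eqref{eq-lin} and Green's formula, the energy is
\[
\eps^2\int_{\Omega_L}\big(\tfrac12|\Psi_a|^4-|\Psi_a|^2\big)\,dx+O(L^2)\,.
\]
The integrand is a finite sum of horizontal plane waves times periodic functions of $x_3$. It thus differs from its mean $-1/(2\beta)$ by the divergence of a bounded field.
\end{proof}

\section{Lower bound of the energy}\label{sec-lb}

We must show that a distortion of the director lowers the threshold $\lambda_*$ at most linearly in its size. A localization error would force $K$ to depend on $\eps$. We avoid this by gluing pointwise inequalities.

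\subsection{A pointwise inequality for the helix}
Put $\|\phi\|_{(z)}^2=\int(1+|x-z|)^{-6}(|\phi|^2+|\nabla\phi|^2)\,dx$. By a \emph{current} we mean a real-bilinear map $(\phi_1,\phi_2)\mapsto\Jb[\phi_1,\phi_2]$, with values in vector fields, which commutes with $\Lambda$ and satisfies
\begin{equation}\label{eq-cur}
\int_{B(z,1)}|\Jb[\phi_1,\phi_2]|\,dx\leq C\|\phi_1\|_{(z)}\|\phi_2\|_{(z)}\qquad(z\in\R^3)\,.
\end{equation}
We write $\Jb[\phi]=\Jb[\phi,\phi]$.

\begin{lem}\label{lem-cal}
There is a real current $\Jb$, equivariant under all rigid motions that preserve $\nb_0$, such that for $\phi\in H^1(\R^3)$
\[
|(\nabla-iq\nb_0)\phi|^2-\lambda_*|\phi|^2\geq\Div\Jb[\phi]\quad\text{in }\mathcal D'(\R^3)\,.
\]
\end{lem}

\begin{proof}
By density, take $\phi\in C_0^\infty$. Functions of $(k,t)\in\R^2\times\T$ will act as Fourier multipliers in each plane $x_3=t$. Put $\xi=(k-qe(t),0)\in\R^3$. For $k=|k|e(\theta)$, put $u_0=-(f'_{|k|}/f_{|k|})(t-\theta)$, so that
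\[
|\xi|^2+\partial_tu_0-u_0^2=\lambda(|k|)\,.
\]
Let $0\leq\chi\leq1$ be a smooth function of $|k|$, equal to one for $||k|-q|\leq q/4$ and to zero for $||k|-q|\geq q/2$. Put $u=\chi u_0$ and
\[
W=|\xi|^2-\lambda_*+\partial_tu-u^2=\chi\,(\lambda(|k|)-\lambda_*)+(1-\chi)(|\xi|^2-\lambda_*)+\chi(1-\chi)u_0^2\,.
\]
Where $\chi<1$ we have $|\xi|^2\geq q^2/16>\lambda_*$. So $W>0$ off the circle $|k|=k_*$, and $W=\lambda(|k|)-\lambda_*$ near it. By Lemma~\ref{lem-k}, the symbol
\[
\bb=\xi-\operatorname{sgn}(|k|-k_*)\sqrt W\;\frac{\xi+\chi e_3}{|\xi+\chi e_3|}
\]
is smooth, and $|\xi-\bb|^2=W$. For large $k$ it equals $\xi\big(1-\sqrt{1-\lambda_*/|\xi|^2}\big)$, a symbol of order $-1$. Thus the kernels of $\bb$ and $u$ are integrable against every polynomial weight, uniformly in $t$.

Write $\equiv$ for equality up to the divergence of a current. If $m$ is $u$ or a component of $\bb$, with kernel $\kappa$, then in each horizontal plane
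\[
\phi_1\,\overline{m\phi_2}-(m\phi_1)\,\overline{\phi_2}=\Div_{x'}\int_{\R^2}\!\int_0^1y\,\kappa(y)\,\phi_1(x'-y+sy)\,\overline{\phi_2(x'+sy)}\,ds\,dy\,.
\]
By the Cauchy--Schwarz inequality, the field on the right satisfies \eqref{eq-cur} with weighted $L^2$ norms alone. The multipliers are bounded in these norms. Using this identity and the Leibniz rule, we get
\begin{gather*}
|u\phi|^2\equiv\overline\phi\,u^2\phi\,,\qquad|\bb\phi|^2\equiv\overline\phi\,|\bb|^2\phi\,,\qquad\overline{\xi\phi}\cdot\bb\phi\equiv\overline\phi\,(\xi\cdot\bb)\phi\,,\\
0\equiv\partial_3(\overline\phi\,u\phi)\equiv2\re(\overline{\partial_3\phi}\,u\phi)+\overline\phi\,(\partial_tu)\phi\,.
\end{gather*}
Expanding the squares and taking real parts,
\[
0\leq|\partial_3\phi+u\phi|^2+|\xi\phi-\bb\phi|^2\equiv|(\nabla-iq\nb_0)\phi|^2-\re\,\overline\phi\,\big(\partial_tu-u^2+2\xi\cdot\bb-|\bb|^2\big)\phi\,.
\]
The last symbol is $\partial_tu-u^2+|\xi|^2-W=\lambda_*$, which proves the inequality. The motions preserving $\nb_0$ form a compact group modulo $\Lambda$. Averaging over this group makes $\Jb$ equivariant, and preserves both the inequality and \eqref{eq-cur}.
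\end{proof}

For a helix $\mb=\nb_g$, let $\Jb_\mb[\phi]$ be the push-forward of $\Jb[\phi\circ g]$ by $g$. By equivariance, it does not depend on the choice of $g$. Lemma~\ref{lem-cal} then holds with $(\mb,\Jb_\mb)$ in place of $(\nb_0,\Jb)$.

\subsection{Estimating the energy with a free director}

\begin{prop}\label{prop-lb}
For $0\leq r\leq\lambda_*+1$ and $0<\eta\leq\frac14$, every minimizer satisfies
\[
\mathcal E(\psi,\nb)\geq\int_{\Omega_L}\Big(\big(\tfrac12-\eta\big)|\psi|^4-\eps|\psi|^2\Big)dx+\Big(K-\frac C\eta\Big)\mathcal D-\frac C\eta L^2\,.
\]
\end{prop}

\begin{proof}
Let $\phi=\chi_L\psi$, where $\chi_L$ is a cut-off with bounded derivatives, equal to $0$ within distance $4$ of $\R^3\setminus\Omega_L$ and to $1$ beyond distance $5$. By \eqref{eq-ell} and the bound on $|\psi|$,
\[
\int_{\Omega_L}|(\nabla-iq\nb)\psi|^2-\lambda_*|\psi|^2\geq\mathcal H-CL^2\,,\qquad
\mathcal H=\int_{\R^3}|(\nabla-iq\nb)\phi|^2-\lambda_*|\phi|^2\,.
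\]
Put $\omega_z^2=\int(1+|x-z|)^{-4}\sum_{j\leq2}|\nabla^j\phi|^2\,dx$. If $g,g'$ both send $0$ to $z$ and have rotation parts $Q,Q'$, differentiation along a path of rotations gives
\[
\|\phi\circ g-\phi\circ g'\|_{(0)}\leq C|Q-Q'|\,\omega_z\,.
\]
Let $X\in C_0^1(B(z,1);\R^3)$. Pulling $X$ back by $g$ and $g'$, and using \eqref{eq-QQ} and \eqref{eq-cur}, we get for any two helices
\begin{equation}\label{eq-Lip}
\Big|\int X\cdot(\Jb_\mb[\phi]-\Jb_{\mb'}[\phi])\Big|\leq C\|X\|_{C^1}\|\mb-\mb'\|_{L^2(B(z,1))}\,\omega_z^2\,.
\end{equation}

Let $\chi_z\geq0$, $z\in\Z^3$, be a smooth partition of unity by translates of one function, with $\chi_z$ supported in $B(z,1)$. Let the helix $\mb_z$ realize $\delta_3(z)$. Since $|\nb|=|\mb_z|=1$,
\[
|(\nabla-iq\nb)\phi|^2-|(\nabla-iq\mb_z)\phi|^2=-2q(\nb-\mb_z)\cdot\im(\overline\phi\,\nabla\phi)\,.
\]
By Sobolev's inequality, the norm of this in $L^1(B(z,1))$ is at most $C\delta_3(z)\omega_z^2$. Lemma~\ref{lem-cal} now gives
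\[
\mathcal H\geq-\sum_z\int\nabla\chi_z\cdot\Jb_{\mb_z}[\phi]-C\sum_z\delta_3(z)\omega_z^2\,.
\]
Since $\sum_z\nabla\chi_z=0$, the first sum equals
\[
\sum_{|z-z'|\leq2}\int\chi_{z'}\nabla\chi_z\cdot\big(\Jb_{\mb_z}[\phi]-\Jb_{\mb_{z'}}[\phi]\big)\,.
\]
For such pairs, $\|\mb_z-\mb_{z'}\|_{L^2(B(z',1))}\leq\delta_3(z)+\delta_3(z')$, and $\omega_z$ and $\omega_{z'}$ are comparable. Thus \eqref{eq-Lip} yields $\mathcal H\geq-C\sum_z\delta_3(z)\omega_z^2$.

By \eqref{eq-ell},
\[
\omega_z^2\leq C\int_{\Omega_L}(1+|x-z|)^{-4}\big(|\psi|^2+(\Div\nb)^2\big)\,dx\,.
\]
We use the Cauchy--Schwarz inequality and Lemma~\ref{lem-Korn} for the first term, and $\delta_3\leq C$ for the second. This gives
\[
\mathcal H\geq-C(\mathcal D+L^2)^{1/2}\|\psi\|_{L^4}^2-C\mathcal D\geq-\eta\|\psi\|_{L^4}^4-\frac C\eta(\mathcal D+L^2)\,.
\]
Adding the remaining terms of \eqref{eq-E} completes the proof.
\end{proof}

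\section{Proof of the main results}\label{sec-proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Part (1) follows from Proposition~\ref{prop-ub} and from Proposition~\ref{prop-lb} with $\eta=\frac14$. Indeed, for $t\geq0$ the quantity $\frac14t^2-\eps t$ is bounded below both by $-[\eps]_+^2$ and by $\frac18t^2-2[\eps]_+^2$.

For part (2), it suffices to prove the assertions along a subsequence of any given sequence of parameters and minimizers. Put $u=\eps^{-1/2}\psi$. In Proposition~\ref{prop-lb}, let $\eta\to0$ so slowly that $\eta K\to\infty$ and $\eta\eps^2L\to\infty$. With Proposition~\ref{prop-ub}, we obtain $\int|u|^4\leq CL^3$, $\mathcal D=o(L^3)$, and
\begin{equation}\label{eq-sandwich}
\frac1{|\Omega_L|}\int_{\Omega_L}\big(\tfrac12|u|^4-|u|^2\big)-o(1)\leq\frac{\mathcal E(\psi,\nb)}{\eps^2|\Omega_L|}\leq-\frac1{2\beta}+o(1)\,.
\end{equation}

We blow up around a random point, following the averaging method of Sandier and Serfaty \cite{SS}. By Lemma~\ref{lem-Korn}, we can choose integers $\rho\to\infty$ with $\rho=o(L)$ and $\rho^3\sum_z\delta_\rho(z)^2=o(L^3)$. Tile space by cubes of side $\rho$ centered on $\rho\Z^3$. After discarding a volume $o(L^3)$, we are left with cubes contained in $\Omega_L$, on each of which $\nb$ is within $o(1)$ of a helix in $L^2$.

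For $x$ in such a cube, with helix $\nb_g$, put
\[
g_x=g\circ S_{g^{-1}(x)}\,,\qquad V_x=(\chi_Lu)\circ g_x\,.
\]
Then $g_x(0)=x$ and $\nb_{g_x}=\nb_g$. Choose $x$ uniformly in the union of the remaining cubes. By \eqref{eq-ell}, $\|V_x\|_{W^{1,4}(B(0,R))}$ has a bounded fourth moment for every $R$. By Morrey's inequality, the laws of $V_x$ are tight on $C(\R^3;\C)$. Let $\PP$ be a subsequential limit.

For fixed $y$, the map $x\mapsto g_x(y)$ is injective and preserves volume on each cube. It moves points by $|y|$, so $x$ and $g_x(y)$ lie in the same cube with probability $1-o(1)$. In that case $V_{g_x(y)}=V_x\circ S_y$. Hence $\PP$ is invariant under all screw motions, and in particular under $\Lambda$. It also follows that the law of $V(y)$ does not depend on $y$, and is the limit of the distributions of $u$ on $\Omega_L$. By the $L^4$ bound, Fatou's lemma and \eqref{eq-sandwich},
\begin{equation}\label{eq-final}
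\MM\big[\tfrac12|V|^4-|V|^2\big]\leq\liminf\frac{\mathcal E(\psi,\nb)}{\eps^2|\Omega_L|}\leq\limsup\frac{\mathcal E(\psi,\nb)}{\eps^2|\Omega_L|}\leq-\frac1{2\beta}\,.
\end{equation}

On any fixed ball and with probability $1-o(1)$, equation \eqref{eq-EL} becomes
\[
-(\nabla-iq\tilde\nb)^2V_x=\big(\lambda_*+\eps-\eps|V_x|^2\big)V_x\,,
\]
where the pulled-back director $\tilde\nb$ is within $o(1)$ of $\nb_0$ in $L^2$. Testing against a countable dense family in $C_0^\infty$ and using the $W^{1,4}$ bound, we see that $\PP$ is carried by solutions of \eqref{eq-lin}.

Proposition~\ref{prop-stat} now forces equality throughout \eqref{eq-final}, which is the energy expansion. It also gives $\PP(\mathcal T)=1$. So $V_x$ belongs to any given open neighborhood of $\mathcal T$ with probability $1-o(1)$. This proves \eqref{eq-local} with $g=g_x$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
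In the slab $\theta_j\leq x_3\leq\theta_{j+1}$, write $x_3=\theta_j+sl_b$. Let $\varphi$ be an affine function of $x'$ with
\[
e^{i\varphi(x')}=-\frac{a_{\theta_{j+1}}}{a_{\theta_j}}\,e^{ik_*(e(\theta_{j+1})-e(\theta_j))\cdot x'}\,,
\]
and put $\zeta=\alpha(2s-1)+i\varphi$. The lines $\zeta\in2\pi i\Z$ lie in the middle plane, are parallel to $\nb_0$, and are spaced by $l_d$.

By \eqref{eq-WKB}, as $q\to\infty$ we have $f(l_bt)/f(0)=G(t)+o(1)e^{-|t|}$ for $|t|\leq N/2$. Also $G(n+t)\leq G(n)G(t)$ for $n,t\geq0$, and $G(1-s)=G(s)|e^\zeta|$. Separating the blocks $j$ and $j+1$ from the others and using \eqref{eq-num}, we get for large $q$
\[
\Psi=a_{\theta_j}f(0)\,e^{ik_*e(\theta_j)\cdot x'}G(s)\,\big(1-e^\zeta+\mathsf r\big)\,,\qquad|\mathsf r|\leq0.1\,(1+|e^\zeta|)\,.
\]
Outside the open tubes, $|\re\zeta|\geq\frac14$ or $\dist(\varphi,2\pi\Z)\geq\frac14$. There
\[
\frac{|1-e^\zeta|}{1+|e^\zeta|}\geq\max\Big(\Big|\tanh\frac{\re\zeta}2\Big|,\Big|\sin\frac\varphi2\Big|\Big)>0.12\,.
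\]
Thus $|\Psi|\geq c(q)>0$ outside the tubes. Around each tube, $\Psi$ has the degree of $1-e^\zeta$, which is $\pm1$. By \eqref{eq-local}, both properties pass to $\psi\circ g$ as soon as $\eta<c(q)$.
\end{proof}

\end{document}
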